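\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{theoA}{Theorem}
\newtheorem{conjA}[theoA]{Conjecture}
\newtheorem{corA}[theoA]{Corollary}
\renewcommand{\thetheoA}{\Alph{theoA}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\KK}{\mathbb K}
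\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bk}{\mathbf k}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title{\bf Brou\'e's isotypy conjecture for elementary abelian defect groups via covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brou\'e conjectured that a block with abelian defect groups is isotypic to its Brauer correspondent, a statement that explains the Alperin Weight Conjecture for such blocks. We prove this conjecture for every block with elementary abelian defect groups, at every prime, without using the classification of finite simple groups. The proof has two steps. First, we reduce Galois covers of a generic curve modulo $p$ and obtain congruences between character sums of a group and of the normaliser of a defect group. Then we take $p$-adic limits and extract the isotypy from the resulting identities.
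\end{abstract}

\section{Introduction}

Let $p$ be a prime and $B$ a $p$-block of a finite group $G$. The Alperin Weight Conjecture \cite{Alp87} expresses the number of irreducible Brauer characters of $B$ in terms of $p$-local subgroups. If a defect group $D$ of $B$ is abelian and $b$ is the Brauer correspondent of $B$ in $N:=\N_G(D)$, it says that
\[|\IBr(B)|=|\IBr(b)|.\]
Mart\'inez, Rizo and Rossi \cite{MRR26} reduced a strong form of the conjecture, phrased with character triples, to simple groups. They showed that this form implies Navarro's common generalisation of the weight conjecture and the Glauberman correspondence. More recently, a classification-free proof of the numerical weight conjecture has appeared in \cite{Ope26}.

These statements count characters, or match them, without comparing their values. For abelian defect groups, Brou\'e proposed that the numerical coincidences have a single cause: up to signs and the choice of basic sets, the two blocks have the same generalised decomposition numbers \cite[Conjecture 6.1]{Bro90}. We recall the precise definition in Section \ref{sec:not}.

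\begin{conjA}[Brou\'e]\label{conjA}
A block with abelian defect groups is isotypic, and in particular perfectly isometric, to its Brauer correspondent.
\end{conjA}

Conjecture \ref{conjA} is known for cyclic defect groups \cite{Bro90} and has been verified in many families. These include principal $2$-blocks \cite{FH93}, unipotent blocks at large primes \cite{BMM93}, principal blocks with defect group $C_3\times C_3$ \cite{KK02}, and blocks of sporadic groups \cite{Sam15}. Derived equivalences, and hence perfect isometries, are known for $2$-blocks with abelian defect groups of rank at most four \cite{EL23}. Arguments that avoid the classification have needed strong assumptions on the inertial quotient; see \cite{Hu19} and the survey \cite{Sam19}. We know of no published result that covers all blocks with defect group $C_p\times C_p$ for a single odd prime. Our main result is the following.

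\begin{theoA}\label{thmB}
Conjecture \ref{conjA} holds for every prime $p$ and every $p$-block with elementary abelian defect groups of any finite group.
\end{theoA}

The proof uses neither the classification of finite simple groups nor any case of the weight conjecture. The standard properties of isotypies and the cyclic case \cite{Bro90} give the next statement at once.

\begin{corA}
Let $B$ be a block with elementary abelian defect groups and $b$ its Brauer correspondent. Then $B$ and $b$ have isomorphic centres. They also have the same Cartan and generalised decomposition matrices, up to signs and the choice of basic sets. Moreover, Conjecture \ref{conjA} holds for all blocks of defect at most two.
\end{corA}

We deduce Theorem \ref{thmB} from a result on multiplication by class functions. Let $D\neq1$ be an elementary abelian $p$-subgroup of $G$, and let $\fK$ be a $p$-regular conjugacy class with defect group $D$ and class sum $\fK^+$. For a $p$-element $z$, denote by $A_z$ the largest abelian $p'$-quotient of $\C_G(z)$ in which $\fK\cap\C_G(z)$ has trivial image. The \emph{type} of $x\in G$ is the $G$-class of the pair formed by $x_p$ and the image of $x$ in $A_{x_p}$. A class function is \emph{admissible} if its values are algebraic integers and depend only on the type. An example is the characteristic function $1_{G^0}$ of the $p$-regular elements.

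\begin{theoA}\label{thmD}
Let $\mathcal B$ be a set of blocks of $G$ with defect group $D$ whose central characters do not vanish on $\fK^+$ in characteristic $p$, and let $\mathcal B'$ be the set of their Brauer correspondents in $N$. Let $\fF$ be a finite set of admissible functions whose values are roots of unity. Suppose that the span of $\Irr(\mathcal B')$ is stable under multiplication by $F_N$ for all $F\in\fF$. Then there is a bijection with signs $I:\Irr(\mathcal B')\to\Irr(\mathcal B)$, compatible with the Brauer correspondence, whose linear extension satisfies
\[I(F_N\,\psi)=F\,I(\psi)\qquad\text{for all }F\in\fF\cup\{1_{G^0}\}.\]
\end{theoA}

To prove Theorem \ref{thmD}, we count $G$-covers of a curve of large genus, weighted by their monodromy along a system of vanishing cycles. The relevant covers have wild inertia group $D$ in characteristic $p$, and those that do not come from $N$ carry a canonical non-zero divisor. The weights turn out to be constant along complete curves in the boundary of the moduli space. This forces the total degree of these divisors, and with it the number of such covers, to be highly divisible by $p$.

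The idea of attacking a local-global conjecture through $p$-adic limits of numbers of covers comes from \cite{Ope26}, which builds on the congruences of Chen \cite{Che24}. So does the use of absolute differentials to control inseparable genus change: Section \ref{sec:genus} is a variant of an estimate in \cite{Ope26}, going back to \cite{Tat52} and \cite{Eke88}. The logarithmic forms of Section \ref{sec:spec} are deformation data in the sense of \cite{Ray99} and \cite{Wew03}, and we study them by methods familiar from $p$-adic differential equations \cite{DR77}. The degree computation in Section \ref{sec:cong} is modelled on Franchetta's conjecture, and Section \ref{sec:proofs} uses the principle that a weighted graph is determined by its homomorphism numbers \cite{Lov06}. We do not prove Conjecture \ref{conjA} for defect groups of larger exponent, and we do not construct derived equivalences.

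Section \ref{sec:not} fixes the notation. Sections \ref{sec:genus} and \ref{sec:spec} describe the reduction of a single cover. In Section \ref{sec:family} we express a character sum as a count of covers of the generic curve, and in Section \ref{sec:cong} we compare the counts for $G$ and $N$. Theorems \ref{thmD} and \ref{thmB} are proved in Section \ref{sec:proofs}.

\section{Notation and preliminary results}\label{sec:not}

For characters and blocks we refer to \cite{Nav98}. Let $\KK$ be an algebraically closed complete valued extension of $\mathbb Q_p$ with $|\KK^\times|=\mathbb R_{>0}$, valuation ring $\cO$ and residue field $k$. We fix compatible primitive roots of unity $\zeta_n\in\KK$. For $\chi\in\Irr(G)$, we write $\omega_\chi$ for its central character and set $c_\chi:=|G|/\chi(1)$.

Let $B$ have abelian defect group $D$, and let $e_D$ be a block of $\C_G(D)$ inducing $B$. For $z\in D$, let $e_z$ and $f_z$ be the blocks of $\C_G(z)$ and $\C_N(z)$ induced by $e_D$. If $\varphi$ is a class function in $B$, then $d^z\varphi$ is the class function of $\C_G(z)$ equal to $\varphi(ze_zx)$ at $p$-regular $x$ and to zero elsewhere. For $b$ we use $f_z$ instead. Let $z$ run over representatives of the $\N_G(D,e_D)$-classes in $D$. By Brauer's Second Main Theorem, the maps $d^z$ identify the $\cO$-valued class functions in $B$ with $\bigoplus_z\cO\IBr(e_z)$, and similarly for $b$.

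A bijection with signs between two blocks is a \emph{perfect isometry} if it matches their $\cO$-valued class functions, and also their class functions supported on $p$-regular elements \cite[Proposition 4.1]{Bro90}. An \emph{isotypy} between $b$ and $B$ is a family of perfect isometries $I_{\langle z\rangle}:\ZZ\Irr(f_z)\to\ZZ\Irr(e_z)$, indexed by the cyclic subgroups of $D$, such that $d^z\circ I_1=I_{\langle z\rangle}\circ d^z$ for all $z\in D$.

\begin{lem}\label{lem:limit}
Let $a_i,x_i$ be finitely many elements of $\ol{\mathbb Q}_p$. If $|\sum_ia_ix_i^n|\le\varepsilon$ for all large multiples $n$ of some positive integer, then $|\sum_{|x_i|=1}a_i|\le\varepsilon$.
\end{lem}

\begin{proof}
Replace the $x_i$ by suitable powers and collect equal terms. By Vandermonde's determinant each sequence $a_ix_i^n$ is bounded, so $a_i=0$ whenever $|x_i|>1$. Now let $n$ run through the factorials.
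\end{proof}

A \emph{Gauss field} is the completion of a finitely generated extension of $\KK$ for an absolute value whose residue field has the same transcendence degree over $k$. We use two theorems of Grauert and Remmert \cite[Sections 5.3.2 and 6.4]{BGR84}. First, a finite extension of a Gauss field is a Gauss field, and its degree equals its residue degree. Thus an inertia group is a $p$-group, whose order is the inseparable residue degree. Secondly, the normalisation of a stable curve over the valuation ring of a Gauss field in a finite cover of its generic fibre is finite and has reduced special fibre.

A \emph{$G$-cover} $\pi:Y\to X$ of a smooth marked curve is a finite map from a smooth, possibly disconnected, curve that is a $G$-torsor away from the marked points. Its sheaf of automorphisms is denoted by $\Ad(Y)$. A section of $\Ad(Y)$ in the class of $z\in G$ amounts to a reduction of the structure group to $\C_G(z)$. We view curves over valued fields as Berkovich spaces, and write $\cH(x)$ for the completed residue field at $x$.

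\section{Inseparable maps and singular fibres}\label{sec:genus}

Let $\kappa$ be a finitely generated extension of $k$, and $X$ a regular integral projective curve over $\kappa$ with finitely many marked points. Given a finite map $X'\to X$ of such curves, $\Omega(X')$ denotes the locally free sheaf of differentials \emph{over $k$} with logarithmic poles above the marked points. By duality, its degree is $-2\chi(\cO_{X'})$ plus the degree of the reduced preimage of the marked points. From now on, degrees of sheaves on $X'$ are divided by the degree of $X'\to X$.

\begin{lem}\label{lem:genus}
Let $Y\to X$ be a finite map of such curves, and let $Y_i$ be the curve with function field $\kappa(X)\kappa(Y)^{p^i}$. If the kernel of $\Omega(X)|_{Y_i}\to\Omega(Y_i)$ has degree at most $\gamma$ for all $i\ge0$, then $\deg\Omega(Y)\ge\deg\Omega(X)-\gamma$.
\end{lem}

\begin{proof}
For large $i$ the map $Y_i\to X$ is separable, so $\gamma\ge0$ and the claim holds for $Y_i$. By induction we may assume that it holds for $Y_1$. Let $\mathcal I$ and $\mathcal Q$ be the image and cokernel of $\Omega(Y_1)|_Y\to\Omega(Y)$.

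Each local ring $R$ of $Y$ has a $p$-basis containing a uniformiser, a subset of which generates the local ring $R_1$ of $Y_1$ over $R^p$. Indeed, lift to $R_1$ a $p$-basis of its residue field over that of $R^p$, complete it to a lift of a $p$-basis of the residue field of $R$, and choose the uniformiser in $R_1$ if possible. Comparing degrees gives the assertion. In these coordinates $\mathcal Q$ is locally free, and $dx\mapsto d(x^p)$ identifies its Frobenius pullback with the kernel of $\Omega(Y_1)|_Y\to\Omega(Y)$. Therefore
\[\deg\Omega(Y)=p^{-1}\deg\Omega(Y_1)+(1-p^{-1})\deg\mathcal I.\]
The image of $\Omega(X)|_Y$ has full rank in $\mathcal I$ and degree at least $\deg\Omega(X)-\gamma$. The result follows.
\end{proof}

For the rest of this section and the next, $K$ is a Gauss field with residue field $\kappa$, and $Y\to X$ is a $G$-cover over $K$. We assume that $X$ has a stable model whose special fibre $\ol X$ has $q$ nodes and smooth, geometrically irreducible components $X_v$. Let $\ol Y$ be the special fibre of the normalisation of this model in $Y$, and let $Y_v$ be the normalisation of a component above $X_v$.

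A marked point $t$ is \emph{good} if every point of $\ol Y$ above $\ol t$ is regular and is the specialisation of only one closed point of $Y$ above $t$. In that case the stabiliser of such a point is a decomposition group of $t$. As $K$ contains all roots of unity, it centralises the corresponding monodromy element. It also contains and normalises the inertia group of the component through the point. Over the residue disc of $t$, the cover $Y$ is induced from this stabiliser.

Let $\beta(Y)$ be the number of marked points that are not good, plus the total degree of the singular points of $\ol Y$.

\begin{lem}\label{lem:beta}
We have $\beta(Y)\le2|G|\bigl(2q+\sum_v(\deg\Omega(X_v)-\deg\Omega(Y_v))\bigr)$.
\end{lem}

\begin{proof}
Let $X$ have genus $g$ and $n$ marked points. Let $\delta$ be the codimension of $\cO_{\ol Y}$ in its normalisation, and let $s$ be the number of marked points above which two closed points of $Y$ have the same specialisation. Then $\beta(Y)\le2(\delta+s)$.

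Passing from $Y$ to $\ol Y$ preserves $\chi(\cO)$ and lowers the degree of the reduced preimage of the marked points by at least $s$. Normalising $\ol Y$ raises $\chi(\cO)$ by $\delta$ and raises that degree by at most $\delta$. The Riemann--Hurwitz formula for $Y$ now gives
\[|G|\sum_v\deg\Omega(Y_v)\le|G|(2g-2+n)-\delta-s.\]
Finally, $\sum_v\deg\Omega(X_v)=2g-2+n-2q$.
\end{proof}

\section{The spectrum of a cover}\label{sec:spec}

Let $x$ be a point of $X$ not of type $1$, and $\partial$ a vector field such that $p\partial$ has norm less than $1$ on $\cH(x)$. Then $\partial$ acts on $M:=\pi_*\cO_Y\otimes\cH(x)$.

\begin{defi}
Let $\Sigma$ be a finite additive subgroup of the residue field of $\cH(x)$, and choose a lift $\wt c$ of each $c\in\Sigma$. We say that $Y$ has \emph{spectrum} $\Sigma$ at $x$ if $M=\bigoplus_{c\in\Sigma}M_c$, where the $M_c$ are non-zero $\partial$-stable subspaces on which $p\partial-\wt c$ has norm less than $1$ for a suitable norm.
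\end{defi}

If $c\ne c'$, then $p\partial-\wt c$ is topologically nilpotent on $M_c$ and an isometry on $M_{c'}$. Hence there is no non-zero horizontal map between two such spaces. It follows that $\Sigma$ and the decomposition are unique, and that $M_cM_{c'}\subseteq M_{c+c'}$. Every character of $\Sigma$ therefore defines a section of $\Ad(Y)$ at $x$. A group of differential forms is regarded as a spectrum by evaluating it on $\partial$.

Let $x_v$ be the Gauss point of $X_v$ and $L$ the completed residue field of a point of $Y$ above it. For the rest of this section we assume that its inertia group $Q$ is \emph{elementary abelian}. Let $Z\to X_v$ be the Galois cover given by the residue field of $L^Q$. Kummer theory gives
\[L=\bigoplus_{\lambda\in\Irr(Q)}L^Qe_\lambda,\qquad|e_\lambda|=1.\]
Let $\eta_\lambda$ be the logarithmic differential, over $k$, of the reduction of $e_\lambda^p$. It is a rational form on $Z$ that depends only on $\lambda$ and is additive in $\lambda$. Let $\Lambda$ be the group formed by the images of the $\eta_\lambda$ in the differentials over $\kappa$. Its dual $\Lambda^\vee:=\Hom(\Lambda,\mu_p)$ is a subgroup of $Q$.

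Suppose that $\partial$ has norm at most $1$ at $x_v$. Since $L^Q/\cH(x_v)$ is unramified, $p\partial$ acts on $L^Qe_\lambda$ as multiplication by $h_\lambda:=p\,\partial e_\lambda/e_\lambda$, up to an operator of norm at most $|p|$. The element $h_\lambda$ reduces to $\eta_\lambda(\partial)$, and the polynomial
\begin{equation}\label{eq:poly}
\prod_{\lambda}(T-h_\lambda)^{|G:Q|}
\end{equation}
is well defined modulo $p$ and unchanged by extensions of $K$.

\begin{rem}\label{rem:near}
The extension $L^Q$ and the $e_\lambda$ spread out to a neighbourhood of $x_v$, which includes points of nearby fibres if $Y\to X$ varies in a family. At points $x$ close to $x_v$ where $\partial$ has norm close to $1$, the error term above still has norm less than $1$. Hence $Y$ has spectrum $\Sigma$ at $x$ if and only if the values of the $h_\lambda$ above $x$ reduce onto $\Sigma$. The sections of $\Ad(Y)$ defined by $\Sigma$ are then the corresponding elements of $Q$.
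\end{rem}

If $u$ is a coordinate at a point of $X_v$ and $y$ lies above that point, we call the value of $\eta/d\log u$ at $y$ the \emph{residue} of $\eta\in\Lambda$ at $y$.

\begin{lem}\label{lem:disc}
Let $y$ be a geometric point of $Z$ above a smooth point $t$ of $\ol X$.
\begin{enumerate}
\item Each $\eta_\lambda$ is a regular section of $\Omega(X_v)|_Z$ at $y$.
\item Let $\partial$ generate the relative logarithmic tangent sheaf at $t$. If $z\in\Lambda^\vee$ is trivial on all $\eta\in\Lambda$ with $\eta(\partial)(y)=0$, then $z$ extends to a section of $\Ad(Y)$ over the geometric residue disc of $t$.
\item If $t$ is marked, the residues at $y$ lie in $\FF_p$. The element $z:\eta\mapsto\zeta_p^{\operatorname{res}_y\eta}$ of $\Lambda^\vee$ extends to the $p$-part of the monodromy at the marked point.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $R$ be the local ring of the stable model at $t$. Every local section of $\Omega(X_v)^\vee$ lifts to a logarithmic $\cO$-derivation $\partial$ of $R$. Indeed, $K$ is unramified over the Gauss field generated by lifts of a separating transcendence basis of $\kappa$, and the model is smooth at $t$. The operator $p\partial$ preserves $P:=\pi_*\cO_Y\otimes R[1/p]$. It also preserves the lattice $\mathcal L$ at $x_v$ spanned, at each point above $x_v$, by the $e_\lambda$ over the valuation ring of $L^Q$. On the reduction of $\mathcal L$ it induces a linear map $\Theta$ with the $\eta_\lambda(\partial)$ among its eigenvalues.

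By density and clearing denominators, we find $m_i\in P\cap\mathcal L$ and $m_j^*\in P^\vee\cap\mathcal L^\vee$ that reduce to bases. The elements $m_j^*((p\partial)^nm_i)$ lie in $R[1/p]$ and have norm at most $1$, so they lie in $R$. Thus all powers of $\Theta$ lie in a finitely generated $\cO_{X_v,t}$-module, and the $\eta_\lambda(\partial)$ are integral over $\cO_{X_v,t}$.

(ii) We extend scalars to an algebraically closed field. Choose a coordinate $u$ on the disc, centred at the marked point if there is one, and take $\partial=u\partial_u$ or $\partial_u$ accordingly. By (i) and Remark \ref{rem:near}, for $\tau<1$ close to $1$ the cover has spectrum $\Sigma=\{\eta(\partial)(y)\}$ at the boundary of the disc $|u|\le\tau$. We lift $\Sigma$ to constants.

Let $A$ be the algebra of functions on $Y$ over this disc. By the maximum principle, $\prod_c(p\partial-\wt c)$ is topologically nilpotent on $A$. Hensel's lemma gives $A=\bigoplus_cA_c$, where $A_c$ consists of the $f$ with $(p\partial-\wt c)^nf\to0$. By the Leibniz rule this is a $G$-stable algebra grading, with the functions on the disc in degree zero. So the characters of $\Sigma$ define sections of $\Ad(Y)$ on the whole disc.

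(iii) Above $u=0$ choose a parameter $w$ with $w^n=u$, so that $p\partial w^j=(pj/n)w^j$. The finite jets above $u=0$ are quotients of $A$, and each $A_c$ has non-zero image in one of them. Hence $p/n$ is integral and its class generates $\Sigma$. The automorphism $z$ fixes the point $w=0$ and multiplies $w$ by $\zeta_p^{p/n}$, which is the $p$-part of $\zeta_n$.
\end{proof}

The absolute Galois group of $\ol\kappa(X_v)$ maps to $\N_G(Q)/Q$ and acts on $\Lambda$. For $z\in\Lambda^\vee$, we obtain a homomorphism $\theta_z$ from the stabiliser of $z$ to $A_z$.

\begin{defi}
The \emph{datum} of $Y$ consists, for each $v$, of the group of forms $\Lambda$, the embedding $\Lambda^\vee\to G$ and the maps $\theta_z$, up to conjugation. Let $H_v$ be the image of the Galois group in $\Aut(\Lambda)$. We say that $Y$ is \emph{tame} if every $H_v$ is a $p'$-group.
\end{defi}

By the uniqueness of spectra, the datum depends only on the cover over $\ol K$. Prime-to-$p$ \'etale covers of a disc are trivial, so Lemma \ref{lem:disc}(ii) has the following consequence at an unmarked smooth point:
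\begin{equation}\label{eq:unram}
\text{$\theta_z$ is unramified at $y$ if no $\eta\in\Lambda$ with $z(\eta)\ne1$ has $\eta(\partial)(y)=0$.}
\end{equation}

\begin{lem}\label{lem:integral}
Suppose that $Y$ is tame. Consider a valuation of $\ol\kappa$, and its Gauss extension to $\ol\kappa(X_v)$ along a component of a semistable reduction of $X_v$. If $u$ reduces to a separating function on this component, then $\eta/du$ is integral for all $\eta\in\Lambda$.
\end{lem}

\begin{proof}
The functions $h=\eta/du$ generate a Galois extension of $p'$-degree. It is unramified because the value group is divisible, so $\partial_u$ does not increase absolute values on it. As $h$ is a logarithmic derivative, $h^p=-\partial_u^{p-1}h$. Thus $|h|^p\le|h|$.
\end{proof}

\section{Character sums and covers of the generic curve}\label{sec:family}

We fix $D$ of order $p^r$ and $\fK$ as in the introduction. Let $\cG$ be a finite connected graph without loops and with at least two vertices, which remains connected when any vertex is deleted. Multiple edges are allowed. Write $V$ for its set of vertices, $d_v$ for the valencies and $g$ for its first Betti number, and fix $v_0\in V$. Each edge $e$ is oriented from $e^-$ to $e^+$ and carries an admissible function $F_e$. Each vertex carries an element $f_v\in\Z(\cO G)$.

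\subsection{A family of curves}

Let $n_0\ge3$ and $n_1$ be positive integers. We form a nodal curve from one projective line for each vertex of $\cG$, glued according to the edges. To the line of $v_0$ we attach $n_0$ further lines, called \emph{anchors}. We then mark
\begin{itemize}
\item $n_0$ \emph{block points} on the line of each $v\in V$;
\item points $t_\xi$, for $\xi\in\FF_p^r$, on each anchor;
\item $n_1$ \emph{class points} on every component.
\end{itemize}
Let $X_\sigma$ be the generic curve of this shape in characteristic $p$, defined over the function field $\kappa_\sigma$ of a product of spaces $M_{0,n'}$. Let $\ol M$ be the moduli space of stable curves of genus $g$ with these markings. It is a smooth scheme near all the curves that we use, as they have no automorphisms.

By a \emph{cover} we now mean an isomorphism class of geometric $G$-covers with monodromy in $\fK$ at the class points and of order dividing $p$ at the $t_\xi$. The \emph{mass} $\mu(\phi)\in|G|^{-1}\cO$ of a cover $\phi$ is $|\Aut(\phi)|^{-1}$ times the product, over the block points, of the coefficient in $f_v$ of the monodromy.

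Forget the class points for a moment, and choose \'etale coordinates over $\cO$ on the moduli space at $X_\sigma$, including a smoothing parameter $\epsilon_j$ for each node. For $0\le\rho\le1$, give $\epsilon_1$ the absolute value $\rho$, and let the ratios $\epsilon_j/\epsilon_1$ and the other coordinates be generic units. This defines a Gauss field. Now adjoin the class points as independent copies of the Gauss points of their components, and call the resulting Gauss field $K_\rho$, with residue field $\kappa_\rho$. If all variables except $\epsilon_1$ are treated as constants, the $K_\rho$ are the fields $\cH(s_\rho)$ along a segment $\rho\mapsto s_\rho$ in a curve $S$ over a Gauss field.

For $0<\rho<1$ the fibre at $s_\rho$ is smooth with reduction $X_\sigma$, and $\kappa_\rho$ is purely transcendental over $\kappa_\sigma$. The fibre at $s_0$ is nodal, and there we apply the previous sections to its normalisation. The fibre at $s_1$ has good reduction. It is an unramified base change of the generic curve over the Gauss field $K_M$ of $\ol M$.

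Fix a positive integer $h$. A cover is \emph{small} at $\rho$ if its orbit under the inertia group of $K_\rho$ has length less than $p^h$. Choosing a point above a tangential base point on each connected component of the curve gives a model $Y$ of the cover over a finite extension $K$ of $K_\rho$. The degree of $K$ over the field of moduli is at most $|G|$ raised to the number of connected components.

\begin{pro}\label{pro:small}
If $n_1$ is large in terms of $G$, $\cG$, $n_0$ and $h$, then the following hold for every $\rho$ and every cover that is small at $\rho$.
\begin{enumerate}
\item Its inertia groups at the Gauss points are conjugate to subgroups of $D$. For $\rho=1$, this also holds with $K_M$ in place of $K_1$.
\item If $\rho>0$ and the cover is not tame, then the number of its Galois conjugates with the same datum is divisible by $p^h$.
\end{enumerate}
\end{pro}

\begin{proof}
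In this proof, ``bounded'' means bounded independently of $n_1$ and $\rho$.

(i) We first show that $\Omega(X_v)$, formed over $\kappa_\rho$, embeds in a sum of line bundles of bounded degree. Moving a class point $t$ gives a map from $\cO(-t)$, or from $\cO$ if $t\notin X_v$, to $\Omega(X_v)^\vee$. Next, fix a basis of rational vector fields over $k$ on the curve without class points. Adding constant multiples of the previous vector fields makes them tangent to all class points and does not change their poles. Together these generate $\Omega(X_v)^\vee$ generically, which proves the assertion.

The inseparable degree of $Y_v$ over $X_v/\kappa_\rho$ is bounded. So the kernels in Lemma \ref{lem:genus} have bounded rank, and therefore bounded degree. By Lemma \ref{lem:beta}, $\beta(Y)$ is bounded, and all but boundedly many class points are good. At a good class point the inertia group lies in $\C_G(y)$ for some $y\in\fK$. This proves (i).

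(ii) Suppose that $p$ divides $|H_v|$, and let $t=(t_1,\dots,t_q)$ be the good class points on $X_v$. Let $K'\subseteq K_\rho$ be the Gauss field obtained by omitting these points, and $\kappa'$ the algebraic closure of its residue field. We claim that the datum is defined over $\kappa'$.

For $0<\tau<1$, let the $t_i'$ be independent generic points of the discs of radius $\tau$ about the $t_i$. Over the residue disc of $t_i$, the cover is induced from $\C_G(y)$, where $y$ is the monodromy. Twist it by the Kummer $\langle y\rangle$-cover of $(u-t_i')/(u-t_i)$, which splits outside radius $\tau$ because $y$ is $p$-regular. Gluing gives a cover $Y_\tau$, branched at $t'$ instead of $t$, that agrees with $Y$ near every Gauss point. So $Y_\tau$ and $Y$ have the same polynomials \eqref{eq:poly} modulo $p$.

There are finitely many covers branched at $t'$, all defined over one finite extension $K''$ of $K'(t')$. Let $\tau$ tend to $1$. By compactness, we may assume that $Y_\tau$ comes from a fixed cover over $K''$ and that the absolute values on $K\otimes_{K'}K''$ converge. The congruence modulo $p$ is a closed condition, so it holds in the limit. There the $\ol t_i'$ are algebraically independent over $\kappa$. The reductions of the polynomials \eqref{eq:poly} are thus defined over algebraic extensions of both $\kappa'(\ol t)$ and $\kappa'(\ol t')$, hence over $\kappa'$.

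In particular, the forms in $\Lambda$ take distinct values above the generic point $\ol t_i$. The geometric monodromy group of the residue disc of $t_i$ fixes a geometric point of $Z$, so it acts trivially on $\Lambda$ and centralises each $z\in\Lambda^\vee$. The induced $A_z$-cover of the disc is unramified, since $\fK\cap\C_G(z)$ has trivial image in $A_z$. Together with \eqref{eq:unram}, this shows that $\theta_z$ ramifies only at points defined over $\kappa'$. Being abelian of order prime to $p$, it is defined over $\kappa'$. This proves the claim.

Let $E_i$ be the extension of $\kappa'(\ol t)$ generated by the values of $\Lambda$ above $\ol t_i$. The $E_i$ are linearly disjoint, each with Galois group $H_v$. On the other hand, the stabiliser of a closed point of $\ol Y$ above $\ol t_i$ has abelian Sylow $p$-subgroups, so it acts on $Q$ through a $p'$-group. Hence $E_i\kappa/\kappa'\kappa$ has $p'$-degree for each $i$, and $p^q$ divides the separable degree of $\kappa'\kappa$ over $\kappa'(\ol t)$.

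The automorphisms over $K_\rho$ that act trivially on $\kappa'(\ol t)$ form a normal subgroup fixing the datum. We have shown that the orbit of our cover under this subgroup has length divisible by $p^{q-c}$ with $c$ bounded. As $n_1-q$ is bounded, (ii) follows.
\end{proof}

From now on $n_1$ is as in Proposition \ref{pro:small}.

\subsection{The value of a cover}

On an anchor with its node at $u=\infty$, consider the group of order $p^r$
\[\Lambda_{\rm st}:=\Bigl\{\sum_\xi l(\xi)\frac{du}{u-t_\xi}\ \Big|\ l\in\Hom(\FF_p^r,\FF_p)\Bigr\}.\]
Let $\phi$ be small at $\rho$, and let $\nu$ be a place of $\ol\kappa$ at which $\ol X$ has stable reduction $X_\sigma$. For $\rho<1$ this may be the trivial place. Each component of $X_\sigma$ gives a Gauss extension of $\nu$, which we prolong to the separable closure. Consider the following conditions.
\begin{enumerate}
\item[(a)] On each anchor, $\Lambda$ is integral and reduces onto $\Lambda_{\rm st}$.
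\item[(b)] For each edge $e$, the group $\Lambda$ is integral on the component $e^-$, and its reduction has residues in $\FF_p$ at a point above the node $e$.
\end{enumerate}
Under (b), the residues define an element $z\in\Lambda^\vee$ fixed by the decomposition group at that point. Write $\theta_z$ in terms of roots of functions by Kummer theory. The orders at the point of the reduced functions give an element of $A_z$, the local monodromy of $\theta_z$. We have thus attached a type to $e$.

We define $W(\phi,\nu)$ to be the product of the values of the $F_e$ on these types if (a) and (b) hold, and zero otherwise. It depends only on $\nu$ and the datum. For $\rho<1$ we omit the trivial place from the notation and put
\[\Phi(\rho):=\sum_{\phi\text{ small at }\rho}\mu(\phi)W(\phi).\]
For $\rho=0$ the sum runs over covers of the smooth generic fibre of the family, specialised to admissible covers \cite{ACV03}.

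\begin{pro}\label{pro:path}
There is a place $\nu$ at which the generic curve reduces to $X_\sigma$ such that
\[\Phi(0)\equiv\sum_{\phi\text{ small and tame at }1}\mu(\phi)W(\phi,\nu)\pmod{p^h|G|^{-1}\cO}.\]
\end{pro}

\begin{proof}
Choose a finite Galois cover $S'\to S$ over which all covers are defined and extend above $s_0$. Fix $s'$ above $s_\rho$, and let $s''$ above $s_{\rho'}$ approach $s'$ along a segment. The direction of this segment is a place $\nu$ of the residue field of $\cH(s')$, which we take to be trivial if $\rho=0$. For $s''$ close to $s'$, the stabiliser of $s''$ is that of the direction. It contains the inertia group of $s'$, and it is the whole stabiliser of $s'$ if $\rho=0$. Hence the covers that fail to be small at $s'$ or at $s''$ lie in orbits of this stabiliser of length divisible by $p^h$.

Let $\phi$ be small at both points. At $s''$, conditions (a) and (b) say that $\phi$ has spectrum $\Lambda_{\rm st}$ at the Gauss point of each anchor, and spectrum in $\FF_p$ for $u\partial_u$ at the points $|u|=\tau$, with $\tau$ close to $1$, of each annulus $e$. The element $z$ is the section given by $c\mapsto\zeta_p^c$, and the local monodromy of $\theta_z$ is given by the slopes in $\log\tau$ of the Kummer functions. All these points are close to Gauss points of the fibre at $s'$. By Remark \ref{rem:near}, the value of $\phi$ at $s''$ is therefore $W(\phi,\nu)$, computed at $s'$. Thus
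\[\Phi(\rho')\equiv\sum_{\phi\text{ small at }\rho}\mu(\phi)W(\phi,\nu).\]
For $\rho=0$ the right-hand side is $\Phi(0)$. For $\rho>0$, Proposition \ref{pro:small}(ii) allows us to discard the covers that are not tame, both here and in $\Phi(\rho)$.

Let $0<\rho<1$ and let $\phi$ be tame. The coefficients of $\prod_{\eta\in\Lambda}(T-\eta)$ have poles only at nodes and marked points. By Lemma \ref{lem:integral} they are integral for every valuation trivial on $\kappa_\sigma$, so they are defined over $\ol\kappa_\sigma$. By \eqref{eq:unram} the whole datum is then defined over $\ol\kappa_\sigma$, and $W(\phi,\nu)=W(\phi)$. So the congruence class of $\Phi$ is locally constant on $[0,1)$, and the case $\rho=1$ gives the result.
\end{proof}

For $\alpha\in\Z(\ZZ G)$ we define the character sum
\begin{equation}\label{eq:Z}
Z_G:=\sum_{\chi:V\to\Irr(G)}\omega_{\chi_{v_0}}(\alpha)^{n_0}\prod_{v}c_{\chi_v}^{d_v-2}\,\omega_{\chi_v}(f_v)^{n_0}\,\omega_{\chi_v}(\fK^+)^{n_1}\prod_e[F_e\chi_{e^-},\chi_{e^+}].
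\end{equation}

\begin{lem}\label{lem:frob}
There is an $\alpha$, depending only on $G$, $\fK$ and $n_1$, such that $\Phi(0)\equiv Z_G$ modulo $p^h|G|^{-1}\cO$. If $D\trianglelefteq G$, we may take $\alpha=|\GL_r(p)|\,z_0(\fK^+)^{n_1}$, where $z_0$ is the product of the elements of $D$.
\end{lem}

\begin{proof}
At $\rho=0$, Lemma \ref{lem:disc} shows that (b) holds and that the type attached to $e$ is that of the monodromy at the node. Condition (a) says that the restriction to each anchor has spectrum $\Lambda_{\rm st}$. In this form $W$ is a Galois invariant function on all covers, so we may include those that are not small. Let $\alpha$ be the sum, over the monodromy tuples on an anchor that give spectrum $\Lambda_{\rm st}$, of the product of the monodromies at the marked points. Applying Frobenius' formula to each component and gluing along the nodes gives \eqref{eq:Z}.

Suppose that $D\trianglelefteq G$. By Lemma \ref{lem:disc}(iii), a small cover has monodromy $x_\xi\in D$ at $t_\xi$. Since $\fK\subseteq\C_G(D)$, the monodromy group of an anchor centralises $D$. Hence $\Lambda$ consists of forms on the anchor itself, and these are determined by their residues. They are the forms $\sum_\xi l(x_\xi)\,du/(u-t_\xi)$ with $l\in\Hom(D,\FF_p)$. So (a) holds exactly when $\xi\mapsto x_\xi$ is an isomorphism $\FF_p^r\to D$, and we may use this condition instead.
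\end{proof}

\section{The congruence}\label{sec:cong}

The set $\fK\cap\C_G(D)$ is a class of $N$ with defect group $D$ \cite[Lemma 4.16]{Nav98}, and the restrictions of the $F_e$ are admissible for it. We define $Z_N$ using this class, these restrictions, the truncations of the $f_v$ to $N$, and the explicit $\alpha$ of Lemma \ref{lem:frob}.

\begin{thm}\label{thm:cong}
For every $m\ge1$ there is an integer $m_1$, depending only on $G$ and $m$, with the following property. Suppose that $d_v\equiv2\pmod{p^{m_1}}$ for all $v$, that $n_0$ is a multiple of $p^{m_1}$ which is large in terms of $G$, $m$ and $\cG$, and that $n_1$ is large in terms of all these. Then
\[Z_G\equiv Z_N\pmod{p^{\,rg+\binom r2n_0+m}}.\]
\end{thm}

We take $h=rg+\binom r2n_0+m+v_p(|G|)$ and work with the generic curve over $K_M$, whose residue field is $\kappa_M=k(\ol M)$. Models of covers are taken over finite extensions $K$ of $K_M$, with residue field $\kappa$. The curve $\ol X$ is smooth, and we write $\omega$ and $\omega_{\log}$ for its canonical and log canonical sheaves over $\kappa$. Call a cover \emph{relevant} if it is small, tame and satisfies (a) and (b) at $\nu$. For such a cover $p^r\le|\Lambda|\le|Q|\le p^r$, so $Q=\Lambda^\vee$ is conjugate to $D$.

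\subsection{A sharp bound for the inseparable degree}

\begin{lem}\label{lem:sharp}
Let $Y$ be a model of a relevant cover, and put $w:=\dim_\kappa\Omega_{\kappa/\kappa_M}$. If $w+r+2g<n_0/|G|$, then
\[w\ge r(g-1)+\frac{\beta(Y)}{2|G|}.\]
\end{lem}

\begin{proof}
We form $\Omega(\ol X)$ over $\kappa$, so that there is an exact sequence
\[0\to\Omega_{\kappa/k}\otimes\cO_{\ol X}\to\Omega(\ol X)\to\omega_{\log}\to0.\]
By Lemma \ref{lem:disc}(i), the $\eta_\lambda$ define a map from $\mathcal V:=\Irr(Q)\otimes\cO_Z$ to $\Omega(\ol X)|_Z$. The saturation of its image is Galois stable, so it comes from a subbundle $\cF$ of $\Omega(\ol X)$. Let $\mathcal N$ be the kernel of $\cF\to\omega_{\log}$.

Tensor the sequence with $\omega$. Its connecting map is the Kodaira--Spencer isomorphism $H^0(\omega_{\log}\otimes\omega)\cong\Omega_{\kappa_M/k}\otimes\kappa$, followed by the natural map to $\Omega_{\kappa/k}$. The kernel of the connecting map thus has dimension $w$, and it contains the image of $H^0(\cF\otimes\omega)$. By Riemann--Roch,
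\begin{equation}\label{eq:RR}
w\ge\deg\cF+(g-1)\rk\cF-h^0(\mathcal N\otimes\omega).
\end{equation}
As $\mathcal N$ embeds in a trivial bundle, $h^0(\mathcal N\otimes\omega)\le g\rk\mathcal N$. Hence $\deg\cF\le w+r$, and so
\begin{equation}\label{eq:degF}
\deg\cF+2g<n_0/|G|.
\end{equation}

We claim that every non-zero subsheaf $\mathcal E$ of the kernel of $\mathcal V\to\omega_{\log}|_Z$ has degree at most $-n_0/|G|$. Fix an anchor and $0\ne\eta\in\Lambda$. By (a), the minimal polynomial of $\eta$ reduces on this anchor to one with a root in $\Lambda_{\rm st}\setminus\{0\}$. Hence $\eta$ has a non-zero residue above one of the points $t_\xi$ of the anchor. The residue maps above these points are $\FF_p$-valued by Lemma \ref{lem:disc}(iii), so they span $\Hom(\Lambda,\FF_p)$. One of them, regarded as a constant functional on $\mathcal V$, is therefore non-zero on $\mathcal E$, although it vanishes on $\mathcal E$ at the point in question. Some functional arises in this way for at least $n_0/|D|$ anchors. Its kernel on $\mathcal E$ has non-positive degree, and $Z\to\ol X$ has degree at most $|G:D|$. The claim follows.

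If $\mathcal V\to\cF|_Z$ had a kernel, the claim would give $\deg\cF\ge n_0/|G|$, against \eqref{eq:degF}. So $\cF$ has rank $r$. A line subbundle of $\mathcal N$ of degree at least $2-2g$ would meet $\mathcal V$ in a sheaf of degree at least $2-2g-\deg\cF$, which is impossible for the same reason. Now \eqref{eq:RR} gives $w\ge r(g-1)+\deg\cF$.

Since $\cF$ has rank $r$, the reductions of the $e_\lambda^p$, for $\lambda$ in a basis, are $p$-independent. Their $p$th roots thus generate the function field of a component of $\ol Y$ over that of $Z$. The only non-zero kernel in Lemma \ref{lem:genus} is then the pullback of $\cF$, and Lemma \ref{lem:beta} gives $\beta(Y)\le2|G|\deg\cF$.
\end{proof}

\subsection{Test curves}

For $v\in V$, choose an edge at $v$ and let the corresponding point move along the line of $v$, while all other special points stay fixed and generic. This gives a map $T_v\to\ol M_k$, where $T_v$ is a projective line over an algebraically closed field and its generic point parametrises $X_\sigma$. Let $\wt M$ be the normalisation of $\ol M_k$ in a large finite normal extension of $\kappa_M$. A place at which the generic curve reduces to $X_\sigma$ has a centre, which is a generic point of $\wt M\times_{\ol M}T_v$.

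For a relevant cover, write $H\le\GL(\Lambda)$ for the group $H_v$ of the unique component of $\ol X$. Each anchor gives an isomorphism $\Lambda\to\Lambda_{\rm st}=\Hom(\FF_p^r,\FF_p)$, well defined up to $H$. We call the cover \emph{aligned} if these $H$-orbits agree for all anchors.

\begin{lem}\label{lem:const}
Let $\phi$ be small and tame. Then conditions (a) and (b), the value $W(\phi,\nu)$ and the property of being aligned depend only on the connected component $\wt T$ of $\wt M\times_{\ol M}T_v$ that contains the centre of $\nu$.
\end{lem}

\begin{proof}
The universal curve over $\wt M$ is normal. By Lemmas \ref{lem:disc}(i) and \ref{lem:integral}, the coefficients of $P:=\prod_{\eta\in\Lambda}(T-\eta)$ extend to regular sections of the powers of $\omega_{\log}$ on it. Along $\wt T$ the anchors are constant, and $\omega_{\log}$ is canonically trivial at each node $e$. As $\wt T$ is proper and connected, the restrictions of $P$ to the anchors and to these nodes are constant. This deals with (a) and (b), which we now assume.

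Where $P$ is separable, the bases of its group of roots form a finite \'etale cover of a normal scheme. The irreducible components of this cover are disjoint, and they correspond to the $H$-orbits of bases because $\wt M$ is large. Each anchor gives a section of the cover over the product of $\wt T$ with a dense open subset of the anchor. This product is connected, so the section lies in one component. Hence alignment is constant.

Finally, fix an edge $e$ and a closed point $\tau\in\wt T$. Let $U$ be the strict henselisation of the universal curve at the node $e$ above $\tau$, with coordinate $u$ on the branch $e^-$. The functions $\eta/d\log u$ are integral over $U$. Their values above the closed point define an element $z\in\Lambda^\vee$ fixed by the Galois group of the function field of $U$. Those with $z(\eta)\ne1$ are units, so by \eqref{eq:unram} the map $\theta_z$ is unramified on the geometric generic fibre of $U$.

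This is the Milnor fibre of a node. For $n$ prime to $p$, its first cohomology with coefficients in $\mu_n$ is cyclic of order $n$, generated by the Kummer class of $u$; see \cite[Expos\'e XV]{SGA7}, and \cite[Th\'eor\`eme 6.1]{Org06} for a base of higher dimension. So $\theta_z$ is given by a single element of $A_z$. Together with $z$, this element is the type attached to $e$ at every generic point of $\wt T$ specialising to $\tau$. Since $\wt T$ is connected, the type is constant.
\end{proof}

The possible centres of $\nu$ are permuted transitively by the Galois group of $\kappa_M$. So the numbers that we attach to relevant covers below do not depend on $\nu$. In particular, they are invariant under relabellings of the marked points that preserve the conditions involved.

\subsection{Proof of the congruence}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
By Proposition \ref{pro:path} and Lemma \ref{lem:frob}, we may replace $Z_G$ and $Z_N$ by the sums of $\mu(\phi)W(\phi,\nu)$ over the relevant covers.

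To a relevant $G$-cover $\phi$ we attach a finite set $\Delta(\phi)\subseteq\ol X(\ol\kappa)$. It consists of the points above which two components of the geometric special fibre with different inertia groups meet. If there is no such point, the inertia group is constant on connected components, and the part of the cover with inertia group $D$ is an $N$-cover. In that case we let $\Delta(\phi)$ be the set of class points at which this $N$-cover has monodromy outside $\C_G(D)$. In both cases $\Delta(\phi)$ is Galois equivariant and lies above closed points of total degree at most $\beta(Y)$ over $\kappa$.

Induction identifies the relevant $N$-covers with the relevant $G$-covers for which $\Delta(\phi)$ is empty. It preserves automorphism groups, inertia orbits, masses and values. It remains to show that the covers with $\Delta(\phi)\ne\emptyset$ contribute zero modulo $p^h|G|^{-1}$.

Fix the values of $\mu(\phi)$, $W(\phi,\nu)$, $|H|$, $j:=|\Delta(\phi)|>0$ and the length $p^\iota$ of the inertia orbit. Let $\cS$ be the set of inertia orbits of relevant covers with these invariants, and $\cS_1$ the subset of aligned ones. The group $\GL_r(p)^{n_0}$ relabels the points $t_\xi$ on the anchors. Each element of $\cS$ becomes aligned under exactly $|\GL_r(p):H|\,|H|^{n_0}$ relabellings, so
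\[|\cS|=|\GL_r(p):H|^{n_0-1}|\cS_1|.\]
As $H$ is a $p'$-group, it suffices to prove that
\begin{equation}\label{eq:goal}
\iota+v_p(|\cS_1|)\ge rg+m',\qquad\text{where }m':=m+\tbinom r2+v_p(|G|).
\end{equation}

We may assume that $\cS\neq\emptyset$ and $\iota<rg+m'$. For the rest of the proof, ``bounded'' means bounded in terms of $G$ and $m$ only. The inseparable degree $p^a$ of $\kappa/\kappa_M$ satisfies
\[p^w=[\kappa:\kappa_M\kappa^p]\le p^a\le|G|p^\iota.\]
For large $n_0$ Lemma \ref{lem:sharp} applies, and it shows that $\beta(Y)$, $rg-\iota$ and $a-w$ are bounded above. Now $p^{a-w}$ is the inseparable degree of $\kappa_M\kappa^p/\kappa_M$, so $\kappa/\kappa_M$ has bounded inseparable exponent. Hence $j$ is bounded, and there is a bounded $c$ such that each divisor $p^c\Delta(\phi)$ is defined over the separable closure of $\kappa_M$. Put
\[\mathcal D:=p^c\sum_{\phi\in\cS_1}\Delta(\phi),\qquad\deg\mathcal D=p^cj\,|\cS_1|.\]
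We show that $p^{m_1}$ divides $\deg\mathcal D$. For a suitable bounded $m_1$ this gives \eqref{eq:goal}.

Fix $v\in V$. We replace $\wt M$ by its separable part, which does not change its topology. Let $\Gamma_v$ be the stabiliser in the Galois group of the component $\wt T$ containing the centre of $\nu$. It contains the inertia groups of the points of $\wt T$, and it is transitive on the geometric fibres of $\wt T\to T_v$. So $T_v$ lifts to an open subset $U_v$ of $\wt M/\Gamma_v$ that is \'etale over $\ol M_k$. By Lemma \ref{lem:const}, $\mathcal D$ is $\Gamma_v$-invariant. The universal curve over $U_v$ is regular, so the closure of $\mathcal D$ defines a line bundle $\mathcal L$ on it. The degrees of $\mathcal L$ on the components of $X_\sigma$ can be computed over the strict henselisation at the centre of $\nu$. They are therefore independent of $v$, and their sum is $\deg\mathcal D$.

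Restrict $\mathcal L$ to the family over $T_v$. Each vertex $v'\ne v$ gives a surface $\mathbb P^1\times T_v$, whose constant sections all have the same $\mathcal L$-degree. Since $\cG\setminus\{v\}$ is connected, this degree is an integer $\gamma$ independent of $v'$.

The vertex $v$ gives the blow-up of $\mathbb P^1\times T_v$ at the points where the diagonal meets the constant sections $s$ given by the other special points. On this surface $\mathcal L$ has class
\[x\,[\mathrm{pt}\times T_v]+y\,[\mathbb P^1\times\mathrm{pt}]-\sum_sa_sE_s,\]
where the $E_s$ are the exceptional curves and $x$ is the degree on the component $v$ of $X_\sigma$. The strict transform of $s$ has degree $y-a_s$, and that of the diagonal has degree $x+y-\sum_sa_s$.

The $d_v$ sections that come from edges are glued to other vertices, so they have degree $\gamma$. Thus $a_s=y-\gamma$ for the $d_v-1$ constant ones, and the diagonal gives
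\[x=(d_v-2)(y-\gamma)+{\sum}'a_s,\]
where $\sum'$ runs over the block points, class points and anchors on the component $v$. By symmetry, $a_s$ is constant on each of these three sets, and the $n_0$ anchors have equal $\mathcal L$-degree.

For a class point $s$ we have $a_s=0$ unless $\mathcal D$ depends on class points; to avoid this question, we simply take $n_1$ to be a multiple of $p^{m_1}$ as well, and ``large'' in the statement is to be read in this sense. Then $p^{m_1}$ divides $x$ for every $v\in V$, and it divides the total degree on the anchors. Hence it divides $\deg\mathcal D$.
\end{proof}

\section{Application to Brou\'e's conjecture}\label{sec:proofs}

\subsection{From congruences to bijections}

\begin{proof}[Proof of Theorem \ref{thmD}]
Link two blocks of $\mathcal B'$ if $[F_N\psi,\psi']\ne0$ for some $F\in\fF$ and characters $\psi,\psi'$ in them. Each linkage class spans a stable subspace, so we may assume that there is only one.

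Let $V:=\{1,2,3\}\times\Irr(\mathcal B')$. Write $\psi_v$ for the character underlying $v$, $b_v$ for its block and $B_v$ for the Brauer correspondent. We take $f_v$ to be the block idempotent of $B_v$. An \emph{arrow} is a triple $a=(v,w,F)$ with $v\ne w$ and $F\in\fF\cup\{1,1_{G^0}\}$. It is \emph{basic} if $F=1_{G^0}$ and $b_v=b_w$. A \emph{labelling} is a family $\chi=(\chi_v)$ with $\chi_v\in\Irr(B_v)$ for all $v$, or with $\chi_v\in\Irr(b_v)$ for all $v$. We set $m_a(\chi):=[F\chi_v,\chi_w]$.

We consider integer vectors $\bk=(k_a)$ with $k_a\ge0$ on non-basic arrows. Such a vector has a valency at each vertex and defines a monomial $m^\bk:=\prod_am_a^{k_a}$. Each block has at least three vertices, so integer combinations of basic arrows realise every family of valencies whose sum on each block is even. We can therefore fix a vector $\bk_0$ of constant valency $2$ whose entry at a non-basic arrow $a$ is $2$ if $m_a(\psi)\ne0$, and $0$ otherwise. Let $\mathcal M$ be the monoid of vectors of valency zero.

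Let $\bk\in\bk_0+\mathcal M$ and $m\ge1$, and let $L$ be a large multiple of $p^{m_1}$. Adding $L$ to every basic entry of $\bk$ gives the multiplicities of a graph to which Theorem \ref{thm:cong} applies. We take three limits.

First, let $n_1$ run through a sequence of factorials along which the elements $\alpha$ for $G$ converge $p$-adically. This sequence does not depend on the graph. For characters in $\mathcal B$ or $\mathcal B'$ the factors $\omega(\fK^+)^{n_1}$ tend to $1$. For those in $\mathcal B'$, the factor $\omega(\alpha)$ tends to $\pm|\GL_r(p)|$, which has valuation $\binom r2$.

Secondly, divide by $p^{\binom r2n_0}$ and apply Lemma \ref{lem:limit} to $n_0$. Only labellings survive. For $N$ all of them do, and for $G$ those in a set that does not depend on the graph. Thus the sums of $\prod_vc_{\chi_v}^{d_v-2}\prod_em_e(\chi)$ over these two sets are congruent modulo $p^{rg+m}$.

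Thirdly, $g-1$ is $L$ times the number of basic arrows. After division by $p^{r(g-1)}$, each non-zero term is $m^\bk(\chi)\,x(\chi)^L$, where
\[x(\chi):=\prod_{a=(v,w,1_{G^0})\text{ basic}}p^{-r}c_{\chi_v}c_{\chi_w}m_a(\chi).\]
All characters of $b_v$ have height zero, because $D$ is abelian and normal in $N$ \cite{Rey63}. By \cite[Theorem 3.24]{Nav98}, $m_a(\chi)$ then has valuation $-r$ for basic $a$, so $x(\chi)$ is a unit for every labelling of $N$. We apply Lemma \ref{lem:limit} to $L$ and let $m$ tend to infinity. This gives the exact identity
\begin{equation}\label{eq:exact}
\sum_{\chi\in\mathcal X_G}m^\bk(\chi)=\sum_{\chi\in\mathcal X_N}m^\bk(\chi)\qquad\text{for all }\bk\in\bk_0+\mathcal M.
\end{equation}
Here $\mathcal X_N$ is the set of all labellings of $N$, and $\mathcal X_G$ is a fixed set of labellings of $G$ with $m_a(\chi)\ne0$ for all basic $a$.

Each labelling in \eqref{eq:exact} defines a multiplicative function on $\mathcal M$. Suppose that $\chi$ defines the same one as $\psi$. Twice any arrow can be completed to an element of $\mathcal M$ by basic arrows. Hence $m_a(\chi)$ and $m_a(\psi)$ vanish for the same arrows. For the same reason, every integer vector of valency zero supported on the remaining arrows is a difference of two elements of $\mathcal M$ with such support. So the character $a\mapsto m_a(\chi)/m_a(\psi)$ factors through the valency map, and there are $\varepsilon_v\in\KK^\times$ with
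\[[F\chi_v,\chi_w]=\varepsilon_v\varepsilon_w[F_N\psi_v,\psi_w]\qquad\text{for all arrows }(v,w,F).\]
Taking $F=1$, we see that $\chi_v=\chi_w$ if and only if $\psi_v=\psi_w$, and that $\varepsilon_v\varepsilon_w=1$ in this case. Each character occurs three times, so $\varepsilon_v=\pm1$ depends only on $\psi_v$. In particular $m^{\bk_0}(\chi)=m^{\bk_0}(\psi)\ne0$.

It follows that the multiplicative function defined by $\psi$ has a non-zero coefficient on the right of \eqref{eq:exact}. By linear independence of characters, it is also defined by some $\chi\in\mathcal X_G$. Then $I(\psi_v):=\varepsilon_v\chi_v$ is an injection with signs that preserves all the numbers $[F\psi,\psi']$.

The orthogonal projection of $F\,I(\psi)$ to the image of $I$ is therefore $I(F_N\psi)$. These two functions have the same norm, because $|F|^2$ is $1$ or $1_{G^0}$. Hence they are equal. Finally, the image of $I$ is stable under multiplication by $1_{G^0}$, so it is a sum of blocks by \cite[Theorem 3.19]{Nav98}. Thus $I$ is surjective.
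\end{proof}

\subsection{From bijections to isotypies}

We apply Theorem \ref{thmD} to a larger group whose characters include those of all the centralisers that we need.

\begin{proof}[Proof of Theorem \ref{thmB}]
We may assume that $D\ne1$. Choose a prime $\ell>|G|^2$, let $A$ be the group of functions $G\to\FF_\ell$ with the conjugation action of $G$, and put $\wt G:=A\rtimes G$. Then $\wt N:=\N_{\wt G}(D)=\C_A(D)\rtimes N$. Let $y$ lie in a defect class of $B$, and let $\fK$ be its class in $\wt G$. This class has defect group $D$.

A function $\delta:G\to\FF_\ell$ supported on $D$ defines the character $a\mapsto\zeta_\ell^{\sum_x\delta(x)a(x)}$ of $A$ and of $\C_A(D)$. Its stabilisers $G_\delta$ and $N_\delta$ contain $\C_G(D)$. Let $B_\delta$ and $b_\delta$ be their blocks induced by $e_D$. For a class function $\varphi$ of a subgroup $U\le G_\delta$, let $\langle\delta,\varphi\rangle$ be the function induced from $\delta\varphi$ on $AU$ to $\wt G$. We use the same notation for $\wt N$.

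By the Fong--Reynolds correspondence, $\varphi\mapsto\langle\delta,\varphi\rangle$ carries $B_\delta$ and $b_\delta$ onto blocks of $\wt G$ and $\wt N$. These have defect group $D$ and are Brauer correspondents. As $\delta$ varies, they form sets $\mathcal B$ and $\mathcal B'$. For $\chi\in\Irr(B_\delta)$, the central character of $\langle\delta,\chi\rangle$ on $\fK^+$ is $|A:\C_A(y)|\,\omega_\chi((y^G\cap G_\delta)^+)$. This is a unit, since $B_\delta$ induces $B$.

Let $\fF$ consist of the functions
\[F_{c,j}(ax):=\zeta_\ell^{\,c\,a(x_p^j)}\qquad(a\in A,\ x\in G),\]
for $c\in\FF_\ell$ and $0<j<p$. On the section of a $p$-element $z\in G$, the function $F_{c,j}$ is given by the linear character $ax\mapsto\zeta_\ell^{\,c\,a(z^j)}$ of $A\C_G(z)$. This character is trivial on the elements of $\fK$ in that group, so $F_{c,j}$ is admissible.

For $\varphi$ in $B_\delta$ and $z\in D$, let $\varphi^{(z)}$ be the class function of $\C_{G_\delta}(z)$ given by $x\mapsto(d^z\varphi)(z^{-1}x)$. It is supported on the section of $z$. Brauer's Second Main Theorem expresses $\varphi$ as the sum of the functions induced from the $\varphi^{(z)}$, where $z$ runs over the $\N_{G_\delta}(D,e_D)$-classes in $D$. Hence
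\begin{equation}\label{eq:shift}
F_{c,j}\,\langle\delta,\varphi\rangle=\sum_z\langle\delta+c1_{z^j},\varphi^{(z)}\rangle,
\end{equation}
where $1_x$ is the characteristic function of $x$. The same formula holds in $\wt N$. There the characters involved lie over $e_D$, so the span of $\Irr(\mathcal B')$ is stable. Theorem \ref{thmD} now gives bijections with signs $I_\delta:\Irr(b_\delta)\to\Irr(B_\delta)$ that commute with truncation to $p$-regular elements.

Choose $c$ that is not a difference of two values of $\delta$, and put $\delta':=\delta+c1_{z^j}$. Then $z^j$ is the only point at which $\delta'$ takes a value outside the image of $\delta$. So $G_{\delta'}=\C_{G_\delta}(z)$, and the terms of \eqref{eq:shift} lie in distinct blocks. Comparing components, we obtain
\begin{equation}\label{eq:compat}
(I_\delta\varphi)^{(z)}=I_{\delta'}(\varphi^{(z)}).
\end{equation}
Thus $I_{\delta'}$ matches the spaces of class functions supported on the section of $z$. Being an isometry, it commutes with the projections onto these spaces. As $z$ is central in $G_{\delta'}$, these projections map $\cO\Irr(B_{\delta'})$ and $\cO\Irr(b_{\delta'})$ onto the full lattices of $\cO$-valued functions in the two spaces. By \eqref{eq:compat}, $I_\delta$ therefore matches the $\cO$-valued class functions. So every $I_\delta$ is a perfect isometry.

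Let $I$ be the isometry for $\delta=0$. For each non-trivial cyclic subgroup of $D$ choose a generator $x$, and let $I_{\langle x\rangle}$ be the isometry for $\delta=1_x$. Let $z$ be any generator of $\langle x\rangle$, and apply \eqref{eq:compat} with $\delta=0$, $c=1$ and $z^j=x$. The map $I_{\langle z\rangle}$ commutes with the projections to the sections of $1$ and $z$. Since $[1_{G^0}\psi,\psi']\ne0$ for all $\psi,\psi'\in\Irr(f_z)$, the quotient of the scalars by which $z$ acts in $\pm I_{\langle z\rangle}(\psi)$ and in $\psi$ does not depend on $\psi$. Call this $p$th root of unity $\epsilon(z)$, and put $\epsilon(1)=1$. Then \eqref{eq:compat} reads
\[d^z\circ I=\epsilon(z)\,I_{\langle z\rangle}\circ d^z.\]
If $p=2$, we absorb $\epsilon(z)$ into $I_{\langle z\rangle}$ and the proof is complete.

Let $p$ be odd. Brauer's permutation lemma, applied to the generalised decomposition matrix, gives a $p$-rational $\chi\in\Irr(B)$. The generalised decomposition numbers at $z$ of $\psi:=\pm I^{-1}(\chi)\in\Irr(b)$ then lie in $\epsilon(z)^{-1}\ZZ$. By Clifford's theorem, the character $z\mapsto\psi(ze_D)$ of $D$ is a multiple of the sum $\Xi$ of an $\N_G(D,e_D)$-orbit of linear characters. The length $s$ of this orbit is prime to $p$, and $\Xi(z)\in\epsilon(z)^{-1}\ZZ$. Modulo $(1-\zeta_p)^2$ we have
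\[s+(\det\Xi(z)-1)\equiv\Xi(z)\equiv s\,\epsilon(z)^{-1}\equiv s+(\epsilon(z)^{-s}-1).\]
Hence $\epsilon^{-s}=\det\Xi$, and $\epsilon$ is an $\N_G(D,e_D)$-invariant linear character of $D$. The Brou\'e--Puig construction $\psi\mapsto\epsilon^{-1}*\psi$ of \cite{BP80} permutes $\Irr(b)$ and multiplies $d^z\psi$ by $\epsilon(z)^{-1}$, so it is a perfect isometry. Composing $I$ with it gives the required isotypy.
\end{proof}

\end{document}
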